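\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\pCap}{pCap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Hitting probabilities of arbitrary sets\\ in high-dimensional critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For critical percolation on $\Z^d$, $d>6$, with mean-field two-point function, we show that the probability that a point is connected to an arbitrary set is comparable to a dyadic potential built from the Riesz capacity of index $d-4$. This proves the conjecture of Asselah, Schapira and Sousi that the percolation capacity is equivalent to this Riesz capacity. We deduce a Wiener test, with a zero--one law, which decides whether the incipient infinite cluster meets a given set infinitely often.

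\medskip
\noindent{\bf Résumé. Probabilités d'atteinte d'ensembles quelconques en percolation critique de grande dimension.}
Nous encadrons la probabilité qu'un point soit relié à un ensemble quelconque par un potentiel dyadique associé à la capacité de Riesz d'indice $d-4$. Ceci établit une conjecture d'Asselah, Schapira et Sousi et conduit à un test de Wiener pour l'amas infini naissant.
\end{abstract}

\section*{Version française abrégée}

On considère la percolation critique sur $\Z^d$, $d>6$, sous l'hypothèse \eqref{T} sur la fonction à deux points. On note $\Cp$ la capacité de Riesz d'indice $d-4$, et $A_m(x)$ la partie de $A$ située dans la couronne dyadique de centre $x$ et de rayon $2^m$.

\medskip
\noindent{\bf Théorème 1.} {\it Uniformément en $A\subset\Z^d$ et $x\in\Z^d$, on a $\PP(x\lr A)\asymp\sum_{m\ge0}2^{-m(d-2)}\Cp(A_m(x))$.}

\medskip
\noindent{\bf Théorème 2.} {\it La capacité de percolation des ensembles finis est équivalente à $\Cp$.}

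\medskip
\noindent{\bf Théorème 3.} {\it L'amas infini naissant contient une infinité de points de $A$ avec probabilité $1$ si la série $\sum_m2^{-m(d-4)}\Cp(A_m(0))$ diverge, et avec probabilité $0$ sinon.}

\medskip
La preuve repose sur une inégalité de sous-additivité stricte, qui tient lieu de l'équation $\Delta u=u^2$.

\section{Introduction}

This paper concerns critical Bernoulli bond percolation on $\Z^d$, $d>6$, either nearest-neighbour or spread-out, and the function
\[
u_A(x)=\PP(x\lr A),
\]
the probability that an open path joins $x$ to a set $A\subset\Z^d$. Nothing is assumed about $A$. Our hypothesis on the model is
\begin{equation}\label{T}
\tau(x,y):=\PP(x\lr y)\asymp\langle x-y\rangle^{2-d},
\end{equation}
where $|x|$ is the supremum norm and $\langle x\rangle=\max(1,|x|)$. It is known to hold for the nearest-neighbour model when $d\ge11$ \cite{Ha,FH}, and for sufficiently spread-out models when $d>6$ \cite{HHS}.

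We address two problems: (a) to find the order of magnitude of $u_A(x)$, uniformly in $A$ and $x$, and (b) to determine the sets that the incipient infinite cluster visits infinitely often.

For branching processes such problems belong to nonlinear potential theory. The hitting function of a closed set by super-Brownian motion is, up to normalization, the maximal solution of $\Delta u=u^2$ outside the set. Dhersin and Le Gall \cite{DL} estimated it by capacities and obtained a Wiener test. Labutin \cite{La} and Marcus and Véron \cite{MV} treated $\Delta u=u^q$ analytically. In \cite{MV} the maximal solution is bounded above and below, at every point, by one series of capacities of dyadic pieces of the set. For branching random walks, a capacity and a Wiener test are due to Zhu \cite{Zh}, and the comparison with a Riesz capacity to Asselah, Schapira and Sousi \cite{ASS1}.

In percolation the branches of a cluster are not independent, and no such equation is available for $u_A$. Already the case where $A$ is the complement of a box centred at $x$ is the one-arm theorem of Kozma and Nachmias \cite{KN}. For finite $A$, Asselah, Schapira and Sousi \cite{ASS2} proved the existence of
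\[
\pCap(A)=\lim_{|z|\to\infty}u_A(z)/\tau(0,z).
\]
They conjectured that $\pCap$ is comparable to the Riesz capacity of index $d-4$, and supported this by estimating it for balls. The lower bound is a second moment computation; the upper bound is the difficulty.

Here we prove the conjecture for all $d>6$ under \eqref{T}. More generally, we show that the two-sided estimate of \cite{MV}, with $q=2$, holds for $u_A(x)$ for every set and every point. We then solve (b) by a Wiener test. We know of no earlier proof of these results.

The guiding idea is that of \cite{MV}: cut the set into dyadic pieces, and show that the hitting function is, up to a constant, already accounted for by a measure of finite energy on the set. The main new ingredient is a substitute for the absorption term $u^2$. The set function $A\mapsto u_A(z)$ is subadditive with constant exactly one, and we show that the defect in this inequality is at least quadratic (Lemma \ref{l:defect}). Summing the defects over all scales produces the measure.

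Several devices are borrowed. Clusters are glued by the triangle argument of Aizenman and Newman \cite{AN}. The use of the Cauchy--Schwarz inequality along an exploration follows O'Donnell and Servedio \cite{OS}; see \cite{DM} for related bounds in percolation. The passage from a concave recursion on a tree to a capacity goes back to Lyons \cite{Ly} and to Pemantle and Peres \cite{PP}. The auxiliary Harnack inequality in Lemma \ref{l:harnack} is close in spirit to \cite{ASS2} and \cite{PS}.

\section{Statement of main results}

From now on $d>6$ and \eqref{T} holds. Positive constants $c,C$, and those implicit in $\asymp$, depend only on the model unless a subscript indicates otherwise. Put $g_k(x)=\langle x\rangle^{k-d}$. The Riesz capacity of index $d-4$ of a finite non-empty set $A$ is given by
\[
\Cp(A)^{-1}=\min\Big\{\sum_{x,y}g_4(x-y)\nu(x)\nu(y):\ \nu\text{ a probability measure on }A\Big\},
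\]
and $\Cp(\emptyset)=0$. For $A\subset\Z^d$, $x\in\Z^d$ and $m\ge0$ let
\[
A_m(x)=\{y\in A:\ 2^m\le\langle y-x\rangle<2^{m+1}\},\qquad
W_A(x)=\sum_{m\ge0}2^{-m(d-2)}\Cp(A_m(x)).
\]
The function $W_A$ is the lattice counterpart of the capacitary potential of \cite{MV} for $q=2$.

\begin{theorem}\label{t:main}
For every $A\subset\Z^d$ and every $x\in\Z^d$,
\[
c\,W_A(x)\le\PP(x\lr A)\le C\,W_A(x).
\]
\end{theorem}

The conjecture of \cite{ASS2} corresponds to distant points.

\begin{theorem}\label{t:cap}
If $A$ is finite and non-empty and $\dist(x,A)\ge\max(1,\diam A)$, then
\[
\PP(x\lr A)\asymp\dist(x,A)^{2-d}\Cp(A).
\]
In particular $\pCap(A)\asymp\Cp(A)$, uniformly over finite sets.
\end{theorem}

The next result concerns the incipient infinite cluster. This is the cluster $\cC(0)$ of the origin under the probability measure defined on cylinder events $E$ by
\begin{equation}\label{iic}
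\PP_\infty(E)=\lim_{|z|\to\infty}\PP(E\mid 0\lr z).
\end{equation}
For the existence of this limit see \cite{HJ,HHH,CCHS}; we use no other result about $\PP_\infty$. Put
\[
\gamma_m=2^{-m(d-4)}\Cp(A_m(0)).
\]

\begin{theorem}\label{t:wiener}
For every $A\subset\Z^d$ we have $\PP_\infty(0\lr A)\asymp\min\big(1,\sum_m\gamma_m\big)$. Moreover,
\[
\PP_\infty\big(\cC(0)\cap A\text{ is infinite}\big)=
\begin{cases}1&\text{if }\sum_m\gamma_m=\infty,\\ 0&\text{if }\sum_m\gamma_m<\infty.\end{cases}
\]
\end{theorem}

For coordinate subspaces a logarithmic correction appears in codimension four.

\begin{corollary}\label{c:flat}
Let $A=\Z^k\times\{0\}^{d-k}$ with $1\le k<d$, and let $r=\dist(x,A)\ge2$. Then
\[
\PP(x\lr A)\asymp
\begin{cases}r^{-2}&\text{if }k>d-4,\\ (r^2\log r)^{-1}&\text{if }k=d-4,\\ r^{k+2-d}&\text{if }k<d-4.\end{cases}
\]
Under $\PP_\infty$, the set $\cC(0)\cap A$ is almost surely infinite if $k\ge d-4$, and almost surely finite otherwise.
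\end{corollary}

\section{Proofs}

\noindent{\em Notation and known facts.}
Let $L$ be the maximal length of an edge. We write $B(x,r)=\{y:|y-x|\le r\}$ and $B_r=B(0,r)$, with integer radii. The unit vectors are $\mathbf e_i$, and $\cC(A)$ is the set of vertices connected to $A$. A connection holds \emph{off} $S$ if it is realized by a path with no vertex in $S$. The corresponding probabilities are $u_A^S$ and $\tau^S$.

We use the Harris and BK inequalities and the tree-graph bounds freely \cite{AN,Gr}. We also use finite energy: if opening $k$ given edges maps an event $E$ into $E'$, then $\PP(E')\ge p_c^k\,\PP(E)$. Two deeper results are quoted, both valid for $d>6$ under \eqref{T}. The first is the one-arm bound of \cite{KN},
\begin{equation}\label{arm}
\PP(0\lr\Z^d\setminus B_r)\le Cr^{-2}.
\end{equation}
In particular all clusters are finite. The second is the bound of Hutchcroft, Michta and Slade \cite{HMS} on the two-point function at parameter $p\le p_c$,
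\begin{equation}\label{mass}
\tau_p(x,y)\le Cg_2(x-y)\exp\big(-c(p_c-p)^{1/2}|x-y|\big).
\end{equation}

Since $d>6$, we have $g_2*g_2\le Cg_4$ and $g_2*g_4\le Cg_6$. The triangle inequality gives
\begin{equation}\label{3G}
g_k(x-w)g_k(w-y)\le Cg_k(x-y)\big(g_k(x-w)+g_k(y-w)\big),\qquad k=2,4,
\end{equation}
and therefore
\begin{equation}\label{Y}
Y(x,y,v):=\sum_w\tau(x,w)\tau(y,w)\tau(v,w)\le C\tau(x,y)\big(g_4(x-v)+g_4(y-v)\big).
\end{equation}

The capacity is monotone, and $1\le\Cp(A)\le Cr^{d-4}$ if $\emptyset\ne A\subset B_r$, $r\ge1$. Thus $\gamma_m\le C$. Let $\mu_A$ be $\Cp(A)$ times a minimizer in the definition of $\Cp(A)$. By first variation, $g_4*\mu_A\ge1$ on $A$, with equality on the support of $\mu_A$. Comparing any point with the nearest point of this support gives $g_4*\mu_A\le2^{d-4}$ everywhere. Integrating against a measure $\nu$ of total mass $\|\nu\|$, we find
\begin{equation}\label{dual}
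g_4*\nu\ge1\text{ on }A\quad\Longrightarrow\quad\Cp(A)\le2^{d-4}\|\nu\|.
\end{equation}

\medskip
\noindent{\em Proof of Theorem \ref{t:main}.}
The upper bound requires four lemmas. The first is a mean value inequality.

\begin{lemma}\label{l:mean}
Let $A,S,D\subset\Z^d$ with $D\neq\emptyset$, and put $\rho(y)=\dist(y,D)$. If $R\ge L$ and $\rho(z)\ge2R$, then
\[
u_A^S(z)-u_A^{S\cup D}(z)\le CR^{-2}\sum_{y:\,0<\rho(y)\le2R}\tau(z,y)\,u_A(y).
\]
\end{lemma}

\begin{proof}
For edge-dependent parameters $\bq\le\bp\le p_c$ we have, on any subgraph, the standard inequality
\begin{equation}\label{res}
\PP_\bp(x\lr A)\le\PP_\bq(x\lr A)+\frac1{1-p_c}\sum_{w\sim w'}\tau_\bq(x,w)\,(\bp-\bq)(ww')\,\PP_\bp(w'\lr A),
\end{equation}
the sum being over oriented edges. To see it, couple the two models by uniform labels and condition on the $\bq$-cluster $\cK$ of $x$. If $\cK$ misses $A$, a $\bp$-open path from $x$ to $A$ leaves $\cK$ for the last time by an edge $ww'$. This edge is $\bp$-open with conditional probability $(\bp-\bq)/(1-\bq)$. The rest of the path lies off $\cK$, where the labels are unconditioned.

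Let $M\ge L$ be a large constant. For an edge $e$, let $\rho(e)$ be the smaller value of $\rho$ at its endpoints. Put
\[
\bp(e)=p_c(1-V(e)),\qquad V(e)=\min\big(1,M^2\rho(e)^{-2}\big)\mathbf 1_{\{\rho(e)\le R\}}.
\]
Edges touching $D$ have $\bp(e)=0$. Let $\Theta$ be the least number such that
\begin{equation}\label{decay}
\tau_\bp(y,z)\le\Theta\,(\rho(y)/R)^2g_2(y-z)\qquad\text{for all }y.
\end{equation}
It is finite, since the left side vanishes on $D$. We claim that $\Theta\le C$.

If $\rho(y)\ge R/2$, then \eqref{decay} holds at $y$ with $C$ in place of $\Theta$. If $\rho(y)<R/2$ and $\rho(y)\le M$, its left side is zero. There remains the case $M<\rho<R/2$, where $\rho=\rho(y)$. Apply \eqref{res} from $y$ to $\{z\}$ with
\[
\bq=\min(\bp,p),\qquad p=p_c\big(1-M^2/(4\rho^2)\big).
\]
The difference $(\bp-\bq)(ww')$ is at most $M^2\rho^{-2}$, and it vanishes unless $\rho(w)>2\rho$. In the latter case $|w-y|>\rho$ and $\rho(w')\le3|w-y|$. Since $|y-z|\ge R$, \eqref{mass} gives
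\[
\tau_\bp(y,z)\le Cg_2(y-z)e^{-cR/\rho}
+\frac{C\Theta M^2}{\rho^2R^2}\sum_{|w-y|>\rho}g_4(w-y)\,e^{-cM|w-y|/\rho}g_2(w-z),
\]
with constants independent of $M$. For every $t\ge1$ we have $\sum_{w\in B(y,t)}g_2(w-z)\le Ct^dg_2(y-z)$. Summing over dyadic shells, we obtain
\[
\tau_\bp(y,z)\le\Big(C+C\Theta M^2\sum_{j\ge0}16^je^{-cM2^j}\Big)(\rho/R)^2g_2(y-z).
\]
For $M$ large this yields $\Theta\le C+\Theta/2$, which proves the claim.

Now apply \eqref{res} to the pair $\bp\le p_c$, in the graph with $S$ deleted. A $\bp$-open path from $z$ avoids $D$, so
\[
u_A^S(z)-u_A^{S\cup D}(z)\le C\sum_{y\sim y'}\tau_\bp(z,y)V(yy')u_A(y').
\]
Only vertices with $0<\rho(y)\le R+L$ contribute. We conclude by \eqref{decay}, together with $V(yy')\rho(y)^2\le(M+L)^2$ and $u_A(y')\le u_A(y)/p_c$.
\end{proof}

For a finite non-empty set $A$ we write $u=u_A$ and
\[
\Gamma_R=B_{3R}\setminus B_R,\qquad F(R)=R^{-2}\sum_{y\in\Gamma_R}u(y),\qquad G(t)=\sup_{|x|\ge t}|x|^{d-2}u(x).
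\]
Lemma \ref{l:mean} with $S=\emptyset$ and $D=B_R$ shows that
\begin{equation}\label{GF}
G(4R)\le CF(R)\qquad\text{if }A\subset B_R,\ R\ge L.
\end{equation}
By \eqref{arm}, $u_{B_t}(w)\le Ct^{-2}$ for $|w|\ge2t$. Inserting this in \eqref{GF} with $R=2t$, we get
\begin{equation}\label{ball}
u_{B_t}(w)\le Ct^{d-4}|w|^{2-d}\qquad\text{for }|w|\ge2t,\ t\ge L.
\end{equation}

The next lemma reverses \eqref{GF} under a weak growth condition. Given an integer $K$, let $\cE_R$ be the set of unit edges lying on the segments $[y,y+K\mathbf e_1]$, $y\in\Gamma_R$. Put
\[
\Pi_A(z,R)=\sum_{e\in\cE_R}\PP(e\text{ is pivotal for }\{z\lr A\}).
\]

\begin{lemma}\label{l:glue}
There are integers $K$, $J\ge16$ and $t_*\ge\max(K,L)$ with the following property. Suppose that $t\ge t_*$, $A\subset B_t$, $R=Jt$ and
\begin{equation}\label{good}
G(t)\le t^{1/2}F(R).
\end{equation}
Then, for $|z|\ge8R$,
\[
\Pi_A(z,R)\ge cR^2|z|^{2-d}F(R)\qquad\text{and}\qquad u(z)\ge c|z|^{2-d}F(R).
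\]
\end{lemma}

\begin{proof}
Put $\theta=|z|^{2-d}$ and $D=B_{2t}$. Until $K$ and $J$ are fixed, $c$ and $C$ do not depend on them. For $y\in\Gamma_R$ let $x=y+K\mathbf e_1$, so that $R/2\le|x|\le4R$, and let
\[
H_y=\{z\lr x,\ y\lr A,\ z\nleftrightarrow A\}.
\]
By BK, $\tau^S(z,x)\ge\tau^D(z,x)-\sum_{w\in S\setminus D}\tau(z,w)\tau(w,x)$ for every $S$. Conditioning on $\cC(A)$ therefore gives
\begin{equation}\label{Hy}
\PP(H_y)\ge u(y)\tau^D(z,x)-\sum_{w\notin D}\tau(z,w)\tau(w,x)\,\PP(y\lr A,\ w\lr A).
\end{equation}
Lemma \ref{l:mean}, with target $\{x\}$ and with $t$ in place of $R$, yields $\tau^D(z,x)\ge(c-CJ^{2-d})\theta$.

If $y$ and $w$ are both connected to $A$, choose an open self-avoiding path from $y$ to $A$. Follow an open path from $w$ to $A$ until it first meets the former path or $B_t$. By BK,
\[
\PP(y\lr A,\ w\lr A)\le u(y)u_{B_t}(w)+\sum_{|v|>t}\tau(y,v)\tau(w,v)u(v).
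\]
In view of \eqref{ball} and \eqref{Y}, the sum in \eqref{Hy} is thus at most
\[
C\theta J^{4-d}u(y)+C\theta\sum_{|v|>t}\big(g_4(x-v)+g_4(z-v)\big)g_2(y-v)u(v).
\]
We add these bounds over $y\in\Gamma_R$. In the double sum, the terms containing $g_4(x-v)$ with $v\in\Gamma_R$ total at most $CK^{6-d}R^2F(R)$, because $g_2*g_4\le Cg_6$. In all other terms we use $u(v)\le t^{2-d}G(t)$ and
\[
\sum_{v\notin\Gamma_R}g_4(x-v)g_2(y-v)\le C_K\dist(y,\Z^d\setminus\Gamma_R)^{6-d},\qquad
\sum_vg_4(z-v)g_2(y-v)\le CR^{6-d}.
\]
As $d\ge7$, these terms total at most $C_Kt^{2-d}G(t)R^{d-1}\log R$. With \eqref{good}, it follows that
\[
\sum_{y\in\Gamma_R}\PP(H_y)\ge\big(c-CJ^{4-d}-CK^{6-d}-C_{K,J}\,t^{-1/2}\log t\big)\,\theta R^2F(R).
\]
We fix $J$ and $K$, and then $t_*$, so that the bracket is at least $c/2$.

Starting from a configuration in $H_y$, open the $K$ edges of $[y,x]$ one at a time. At some step $\{z\lr A\}$ begins to hold, and the edge opened at that step is pivotal. By finite energy,
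\[
\PP(H_y)\le p_c^{-K}\sum_{e\subset[y,x]}\PP(e\text{ is pivotal}).
\]
Each edge lies on at most $K$ segments, so the first assertion follows.

Let $X$ be the number of open pivotal edges in $\cE_R$. Then $\EE X=p_c\Pi_A(z,R)\ge c\theta R^2F(R)$. Every open self-avoiding path from $z$ to $A$ uses all these edges. Hence, by BK and summing over oriented edges $e=(e^-,e^+)$ and $f$ of $\cE_R$,
\[
\EE X^2\le\sum_f\tau(z,f^-)u(f^+)+2\sum_{e,f}\tau(z,e^-)\tau(e^+,f^-)u(f^+)\le C\theta R^4F(R).
\]
Here we used that $u\le p_c^{-K}u(y)$ on $[y,y+K\mathbf e_1]$. Finally, $u(z)\ge(\EE X)^2/\EE X^2\ge c\theta F(R)$.
\end{proof}

The factor $t^{1/2}$ in \eqref{good} is large enough for a suitable scale to be found in a bounded number of trials.

\begin{lemma}\label{l:harnack}
There is an integer $\Lambda\ge 2K$ such that, if $\emptyset\neq A\subset B_r$, $r\ge1$, $R=\Lambda r$ and $|z|\ge8R$, then
\[
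|x|^{d-2}u_A(x)\asymp|z|^{d-2}u_A(z)\quad\text{for }|x|\ge R/2,\qquad\text{and}\qquad\Pi_A(z,R)\ge cR^2u_A(z).
\]
\end{lemma}

\begin{proof}
Let $t_j=2(4J)^jr_1r$, where $r_1\ge t_*$ is a large integer constant. By \eqref{ball}, $G(t_0)\le Ct_0^{d-4}$. If \eqref{good} fails for $t=t_j$, then \eqref{GF} gives
\[
G(t_{j+1})\le CF(Jt_j)\le Ct_0^{-1/2}G(t_j).
\]
If it failed for all $j<2d$, we would get $G(t_{2d})\le Ct_0^{-4}$. But $G\ge c$ by \eqref{T}, as $A$ is non-empty. So, for $r_1$ large, \eqref{good} holds for some $t_j$ with $j<2d$. By Lemma \ref{l:glue} and \eqref{GF} there is then a constant $\Lambda_0$ such that
\[
|x|^{d-2}u(x)\asymp F(Jt_j)\qquad\text{for all }|x|\ge\Lambda_0r .
\]
Now let $t=\Lambda_1r$ with an integer $\Lambda_1\ge\max(\Lambda_0,t_*)$. The last estimate gives $G(t)\le CF(Jt)$, with $C$ independent of $\Lambda_1$. Thus \eqref{good} holds once $\Lambda_1$ is large. Take $\Lambda=J\Lambda_1$ and apply Lemma \ref{l:glue} again.
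\end{proof}

We come to the inequality that replaces $\Delta u=u^2$.

\begin{lemma}\label{l:defect}
There are constants $\kappa,c>0$ such that the following holds for every $k$. Let $A^1,\dots,A^k$ be non-empty subsets of $B_r$, $r\ge1$, with union $A$. Let $|z|\ge8\Lambda r$ and $\sigma=\sum_iu_{A^i}(z)$. If $u_{A^i}(z)\le\kappa\sigma$ for every $i$, then
\[
u_A(z)\le\sigma-\frac ck\,r^{4-d}|z|^{d-2}\sigma^2 .
\]
\end{lemma}

\begin{proof}
Put $R=\Lambda r$, $\theta=|z|^{2-d}$ and $E_i=\{z\lr A^i\}$. Order the edges and explore $\cC(z)$ as follows. At step $n$, reveal the state $\omega(e_n)\in\{0,1\}$ of the first unrevealed edge $e_n$ that touches the part of $\cC(z)$ found so far. The process stops almost surely, having revealed exactly the edges that touch $\cC(z)$. Let $(\mathcal F_n)$ be its filtration. Define
\[
\pi^i_e=\PP(e\text{ is pivotal for }E_i\mid\mathcal F_{n-1})\quad\text{on }\{e_n=e\},
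\]
and $\pi_e^i=0$ if $e$ is never revealed. Since $E_i$ is increasing, the martingale $\PP(E_i\mid\mathcal F_n)$ has increments $(\omega(e_n)-p_c)\pi^i_{e_n}$. Its limit is $\mathbf 1_{E_i}$. By orthogonality of the increments,
\begin{equation}\label{cov}
\PP(E_i\cap E_j)-\PP(E_i)\PP(E_j)=p_c(1-p_c)\sum_e\EE[\pi^i_e\pi^j_e].
\end{equation}
All the terms on the right are non-negative, and we keep only those with $e\in\cE_R$.

A pivotal edge touches $\cC(z)$, so $\EE\pi^i_e=\PP(e\text{ is pivotal for }E_i)$. The expected number of revealed edges in $\cE_R$ is at most $CR^d\theta$. The Cauchy--Schwarz inequality and Lemma \ref{l:harnack} give
\[
\sum_{e\in\cE_R}\EE\Big[\Big(\sum_i\pi^i_e\Big)^2\Big]\ge\frac{\big(\sum_i\Pi_{A^i}(z,R)\big)^2}{CR^d\theta}\ge c_1R^{4-d}\theta^{-1}\sigma^2 .
\]

To bound the diagonal terms, let $e_n=\{x,y\}$, with $x$ in the part $\cK$ of $\cC(z)$ found before step $n$. If $e_n$ is pivotal for $E_i$, then $y\lr A^i$ off $\cK$, and this event involves unrevealed edges only. So for $e_n=e\in\cE_R$, Lemma \ref{l:harnack} gives $\pi_e^i\le u_{A^i}(y)\le CR^{2-d}\theta^{-1}u_{A^i}(z)$. Therefore
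\[
\sum_{e\in\cE_R}\sum_i\EE[(\pi^i_e)^2]\le C_1R^{4-d}\theta^{-1}\sum_iu_{A^i}(z)^2\le C_1\kappa R^{4-d}\theta^{-1}\sigma^2 .
\]
Choose $\kappa=c_1/(2C_1)$ and let $X=\sum_i\mathbf 1_{E_i}$. Summing \eqref{cov} over $i\ne j$, we get $\EE[X(X-1)]\ge cr^{4-d}\theta^{-1}\sigma^2$. The lemma follows, since
\[
\sigma-u_A(z)=\EE(X-1)_+\ge\EE[X(X-1)]/k.\qedhere
\]
\end{proof}

\noindent{\em The upper bound.}
Fix an integer $\beta\ge2$ with $\kappa^2\beta^{d-4}\ge2$. Let $Q_0$ be a lattice cube whose side $\ell(Q_0)$, counted in vertices, is a power of $\beta$. We claim that
\begin{equation}\label{far}
u_A(z)\le C\dist(z,Q_0)^{2-d}\Cp(A)\qquad\text{if }\emptyset\ne A\subset Q_0,\quad\dist(z,Q_0)\ge8\Lambda\ell(Q_0).
\end{equation}

Divide $Q_0$ into $\beta^d$ equal cubes, its children, and continue down to single vertices. Keep only the cubes that meet $A$. Put
\[
h(Q)=\dist(z,Q_0)^{d-2}u_{A\cap Q}(z),\qquad s(Q)=\sum_{Q'\text{ child of }Q}h(Q')\ \ge\ h(Q),
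\]
the latter for $\ell(Q)>1$. Define a measure $\nu$ on $A$ by $\nu(Q_0)=h(Q_0)$ and $\nu(Q')=\nu(Q)h(Q')/s(Q)$ for each child $Q'$ of $Q$. The ratio $\eta(Q)=\nu(Q)/h(Q)$ equals $1$ at $Q_0$. On all the children of $Q$ it has the same value
\[
\eta^+(Q)=\eta(Q)h(Q)/s(Q)\le\eta(Q).
\]
We estimate the finite sum $I=\sum_QI(Q)$, where $I(Q)=\nu(Q)^2\ell(Q)^{4-d}$. There are three kinds of cubes.

(i) $Q$ is a single vertex. Then $\nu(Q)\le h(Q)\le C$ by \eqref{T}. These cubes contribute at most $C\|\nu\|$.

(ii) $Q$ has a child $Q'$ with $h(Q')>\kappa s(Q)$. Then $I(Q')\ge\kappa^2\beta^{d-4}I(Q)\ge2I(Q)$. Distinct cubes have distinct children, so these cubes contribute at most $I/2$.

(iii) For every other cube, Lemma \ref{l:defect} applies after a translation, with $r=\ell(Q)$ and $k\le\beta^d$. It gives $s(Q)-h(Q)\ge c\,\ell(Q)^{4-d}s(Q)^2$, whence
\[
\eta(Q)-\eta^+(Q)\ge c\,\eta(Q)s(Q)\ell(Q)^{4-d}\ge c\,\nu(Q)\ell(Q)^{4-d}.
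\]
These cubes contribute at most
\[
C\sum_{x\in A}\nu(x)\sum_{Q\ni x,\ \ell(Q)>1}\big(\eta(Q)-\eta^+(Q)\big)\le C\|\nu\|,
\]
because the inner sum telescopes.

Altogether $I\le C\|\nu\|$. For $x,y\in Q_0$,
\[
g_4(x-y)\le C\sum_{1\le\beta^j\le\ell(Q_0)}\beta^{j(4-d)}\mathbf 1_{\{|x-y|\le\beta^j\}} .
\]
Two points within distance $\beta^j$ lie in equal or adjacent cubes of side $\beta^j$. Hence the $\nu\otimes\nu$ measure of such pairs is at most $3^d\sum_{\ell(Q)=\beta^j}\nu(Q)^2$, and
\[
\sum_{x,y}g_4(x-y)\nu(x)\nu(y)\le CI\le C\|\nu\|.
\]
Thus $\Cp(A)\ge c\|\nu\|=c\,h(Q_0)$, which is \eqref{far}.

Now let $A$ and $x$ be arbitrary. If $m$ exceeds a suitable constant, $A_m(x)$ is covered by a bounded number of cubes $Q_0$ as above with $\dist(x,Q_0)\ge\max(2^{m-1},8\Lambda\ell(Q_0))$. By \eqref{far} and monotonicity of the capacity,
\[
u_{A_m(x)}(x)\le C2^{-m(d-2)}\Cp(A_m(x)).
\]
For the remaining $m$ this holds because non-empty sets have capacity at least $1$. Summing over $m$ gives $u_A(x)\le CW_A(x)$.

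\medskip
\noindent{\em The lower bound.}
We may suppose that $x=0$ and that only finitely many of the sets $A_m=A_m(0)$ are non-empty. Let
\begin{equation}\label{Z}
\mu=\sum_m\mu_{A_m},\qquad Z=\mu(\cC(0)).
\end{equation}
Then $\EE Z\asymp W_A(0)=\sum_m4^{-m}\gamma_m$. For $b\in A_m$,
\begin{equation}\label{pot}
g_4*\mu_{A_l}(b)\le C\quad\text{if }|l-m|\le1,\qquad g_4*\mu_{A_l}(b)\le C\gamma_l\quad\text{if }|l-m|\ge2 .
\end{equation}
The tree-graph bound, \eqref{Y} and \eqref{pot} yield
\[
\EE Z^2\le C\sum_{|a|\le|b|}\mu(a)\mu(b)g_2(b)\big(g_4(a)+g_4(a-b)\big)
\le C\sum_m4^{-m}\gamma_m\Big(1+\sum_{l\le m}\gamma_l\Big).
\]
Since $\sum_{m\ge l}4^{-m}\gamma_m\le C4^{-l}$, this is at most $CW_A(0)$. Hence $u_A(0)\ge(\EE Z)^2/\EE Z^2\ge cW_A(0)$. \qed

\medskip
\noindent{\em Proof of Theorem \ref{t:cap}.}
At most two of the sets $A_m(x)$ are non-empty, and for them $2^m\asymp\dist(x,A)$. The sum of their capacities is comparable to $\Cp(A)$, by monotonicity and \eqref{dual}. Apply Theorem \ref{t:main}. \qed

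\medskip
\noindent{\em Proof of Theorem \ref{t:wiener}.}
We first bound the probability of meeting one dyadic piece.

\begin{lemma}\label{l:iicup}
For every $A$ and $m$, $\PP_\infty(0\lr A_m(0))\le C\gamma_m$.
\end{lemma}

\begin{proof}
We may suppose that $A=A_m(0)\ne\emptyset$. Put $R=2^m$, $\gamma=\gamma_m$ and $\mu=\mu_A$, so that $\|\mu\|=\gamma R^{d-4}$. Let $\delta$ be a small constant. We may assume that $\gamma\le\delta(100L)^{2-d}$, since otherwise there is nothing to prove.

Let $D$ be the set of $w$ such that $\mu(B(w,\ell))>\delta\ell^{d-2}R^{-2}$ for some integer $\ell\ge1$. Any such ball meets $A$ and has $\ell\le R/(100L)$. By the Vitali covering lemma, there are finitely many disjoint such balls $B(w_i,\ell_i)$ for which the balls $D_i=B(w_i,3\ell_i)$ cover $D$. In particular $\sum_i\ell_i^{d-2}\le\delta^{-1}\gamma R^{d-2}$.

Let $|z|\ge8R$. Apply Lemma \ref{l:mean} from $0$ to $\{z\}$, with the set $D_i$, with $S=\bigcup_{j<i}D_j$, and with $L\ell_i$ in place of $R$. Summing over $i$ gives
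\begin{equation}\label{avoid}
\tau(0,z)-\tau^D(0,z)\le C\tau(0,z)\sum_i(\ell_i/R)^{d-2}\le C\delta^{-1}\gamma\,\tau(0,z).
\end{equation}

For $w\notin D$, separating the scales below and above $R$,
\[
g_4*\mu(w)\le C\sum_{j\ge0}2^{j(4-d)}\mu(B(w,2^j))\le C(\delta+\gamma)\le 2^{3-d}
\]
if $\delta$ is small enough. This fixes $\delta$. On $B(w,\ell)$, the part of $\mu$ outside $B(w,2\ell)$ has potential at most $2^{d-4}g_4*\mu(w)\le1/2$. The part inside therefore has potential at least $1/2$ on $A\cap B(w,\ell)$. By \eqref{dual}, $\Cp(A\cap B(w,\ell))\le C\mu(B(w,2\ell))$ for all $\ell\ge1$. Theorem \ref{t:main} now gives
\[
u_A(w)\le C\sum_b\mu(b)\tau(w,b)\qquad\text{for }w\notin D.
\]
If $0\lr z$ off $D$ and $0\lr A$, then some $w\notin D$ is connected disjointly to $0$, to $z$ and to $A$. By BK and \eqref{Y}, this has probability at most $C\sum_b\mu(b)Y(0,z,b)\le C\gamma\,\tau(0,z)$. With \eqref{avoid}, we get $\PP(0\lr A\mid0\lr z)\le C\gamma$. The bound passes to $\PP_\infty$, because $\{0\lr A\}$ is an increasing union of cylinder events.
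\end{proof}

For the zero--one law we need moment estimates whose constants are unaffected by conditioning.

\begin{lemma}\label{l:moments}
Let $\Xi$ be an event prescribing the states of finitely many edges, possibly none, with $\PP_\infty(\Xi)>0$. There is $n=n(\Xi)$ such that, for $|a|,|b|\ge n$,
\[
\PP_\infty(0\lr a\mid\Xi)\ge c\,g_4(a),\qquad
\PP_\infty(0\lr a,\ 0\lr b\mid\Xi)\le C\,\Psi(a,b),
\]
where $\Psi(a,b)=g_4(a-b)\big(g_4(a)+g_4(b)\big)$. The constants $c,C$ do not depend on $\Xi$.
\end{lemma}

\begin{proof}
The measure $\PP'=\PP(\cdot\mid\Xi)$ is a product measure. Let $\tau'$ be its two-point function and let $\alpha=\PP_\infty(\Xi)/\PP(\Xi)$. By \eqref{iic}, for cylinder events $E$,
\begin{equation}\label{cond}
\PP_\infty(E\mid\Xi)=\lim_{|z|\to\infty}\frac{\PP'(E,\ 0\lr z)}{\alpha\,\tau(0,z)} .
\end{equation}
In particular $\tau'(0,z)/\tau(0,z)\to\alpha$. Let $B$ be a ball centred at $0$ that contains the prescribed edges. By BK, both $\tau(x,y)$ and $\tau'(x,y)$ lie between $\tau^B(x,y)$ and $\tau^B(x,y)+C_\Xi\, g_2(x)g_2(y)$. In view of \eqref{3G}, there is a ball $O\supset B$ such that
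\begin{equation}\label{comp}
\frac12\le\frac{\tau'(x,y)}{\tau(x,y)}\le2,\qquad\frac12\le\frac{\tau'(0,y)}{\alpha\,\tau(0,y)}\le2\qquad\text{for }x,y\notin O.
\end{equation}
Moreover $\tau'\le C_\Xi\tau$ everywhere. We take $n$ much larger than the radius of $O$, and let $|z|\to\infty$ with $a,b$ fixed.

\smallskip
\emph{Second estimate.} By the tree-graph bound, $\PP'(0\lr a,\,0\lr b,\,0\lr z)$ is at most the sum of
\begin{equation}\label{tree}
\sum_{v,w}\tau'(0,v)\tau'(v,s_1)\tau'(v,w)\tau'(w,s_2)\tau'(w,s_3)
\end{equation}
over $(s_1,s_2,s_3)=(z,a,b),\ (a,b,z),\ (b,a,z)$. We shall use the inequality, valid for all $a,b$,
\begin{equation}\label{conv}
\sum_wg_4(w)g_2(w-a)g_2(w-b)\le C\Psi(a,b).
\end{equation}
To check it, let $|a|\le|b|$. The terms with $|w|\ge|a|/2$ give at most $Cg_4(a)g_4(a-b)$. The others give at most $C|a|^4g_2(a)g_2(b)\le Cg_4(a)g_4(b)$, and $g_4(a)g_4(b)\le C\Psi(a,b)$ by \eqref{3G}.

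Consider first the terms of \eqref{tree} with $v,w\notin O$. By \eqref{comp} we may replace $\tau'$ by $\tau$ at the cost of a factor $32\alpha$. If $s_1=z$, we sum over $v$ by \eqref{Y} and then use \eqref{conv}. This gives $C\alpha\tau(0,z)(\Psi(a,b)+o(1))$. If $s_1=a$, we sum over $w$ by \eqref{Y} and apply \eqref{3G} to $\tau(0,v)\tau(v,z)$. This gives
\[
C\alpha\tau(0,z)\Big(\sum_vg_2(v)g_2(v-a)g_4(v-b)+o(1)\Big).
\]
By \eqref{conv} with the origin moved to $b$, the last sum is at most $Cg_4(a)(g_4(b)+g_4(a-b))\le C\Psi(a,b)$. The case $s_1=b$ is symmetric.

In the remaining terms a vertex of $O$ can be moved to $0$ at the cost of a factor $C_\Xi$. Using $Y(0,s_1,0)\le C\tau(0,s_1)$ when this vertex is $w$, we find that they total at most
\[
C_\Xi\,\tau(0,s_1)Y(0,s_2,s_3)\le C_\Xi\,n^{-2}\tau(0,z)\big(\Psi(a,b)+o(1)\big).
\]
Here we used \eqref{Y} and the fact that $g_2\le n^{-2}g_4$ at $a$ and $b$. We take $n$ so large that $C_\Xi n^{-2}\le\alpha$. The estimate follows from \eqref{cond}, applied to connections within larger and larger balls.

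\smallskip
\emph{First estimate.} Now let $(s_1,s_2,s_3)=(0,a,z)$. Let $K_1$ be a large integer constant and suppose that $n\ge2K_1$. For $2|a|\le|w|\le3|a|$ put $x_i=w+K_1\mathbf e_i$, $i=1,2,3$. Let $H_w$ be the event that $s_i\lr x_i$ for each $i$ and that the three clusters are distinct.

Generate these clusters successively from three independent configurations, each cluster being taken off the preceding ones. Suppose that $s_i\lr x_i$ in the $i$th configuration for each $i$, but that $H_w$ fails. Then, for some $i<j$, an open self-avoiding path from $s_j$ to $x_j$ in the $j$th configuration meets the cluster of $s_i$ in the $i$th. By BK,
\[
\frac{\PP'(H_w)}{\prod_i\tau'(s_i,x_i)}\ge1-\sum_{i<j}\sum_{v,v'}
\frac{\tau'(s_i,v)\tau'(v,x_i)}{\tau'(s_i,x_i)}\,\tau'(v,v')\,\frac{\tau'(s_j,v')\tau'(v',x_j)}{\tau'(s_j,x_j)} .
\]
By \eqref{comp} and \eqref{3G}, the terms with $v,v'\notin O$ total at most
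\[
C\sum_{i<j}\ \sum_{s\in\{s_i,x_i\}}\ \sum_{s'\in\{s_j,x_j\}}g_6(s-s')\le CK_1^{6-d}.
\]
The terms with $v\in O$ or $v'\in O$ total at most $C_\Xi n^{4-d}$, because $|s_j|,|x_j|\ge n$ for $j\ge2$. We fix $K_1$, independently of $\Xi$, and then $n$, and obtain
\[
\PP'(H_w)\ge c\alpha|a|^{4-2d}\tau(0,z).
\]
Requiring in addition that $\cC(\{0,a\})\subset B_N$ lowers this probability by at most
\[
\PP'\big(\cC(\{0,a\})\not\subset B_N\big)\,\tau'(z,x_3).
\]
So the bound persists, with $c/2$, for some $N\ge4|a|$ that does not depend on $z$.

Let $H'_w$ be the event that all the edges in $B(w,K_1)$ are open, that $0\lr a$ within $B_N$, that $0\lr z$, and that closing the edges in $B(w,K_1)$ leaves $0,a,z$ in three distinct clusters. By finite energy, $\PP'(H_w')\ge c\alpha|a|^{4-2d}\tau(0,z)$.

Two events $H'_w$ and $H'_{w'}$ with disjoint boxes cannot both occur. Indeed, close the edges of the first box. The second box is connected, so it meets at most one of the clusters of $0,a,z$. In the original configuration the other two points are joined through the first box and off the second, which contradicts $H'_{w'}$. Hence at most $(4K_1+1)^d$ of these events occur together. Summing over $w$ gives
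\[
\PP'(0\lr a\text{ within }B_N,\ 0\lr z)\ge c\alpha\,g_4(a)\,\tau(0,z),
\]
and \eqref{cond} completes the proof.
\end{proof}

Let $\Xi$ and $n$ be as in Lemma \ref{l:moments}, and let $A$ be a finite non-empty set disjoint from $B_n$. Put $\Sigma=\sum_m\gamma_m$ and define $Z$ by \eqref{Z}. The lemma and \eqref{pot} give
\[
\EE_\infty[Z\mid\Xi]\ge c\Sigma,\qquad
\EE_\infty[Z^2\mid\Xi]\le C\sum_a\mu(a)g_4(a)\,(g_4*\mu)(a)\le C\Sigma(1+\Sigma).
\]
Consequently
\begin{equation}\label{low}
\PP_\infty(0\lr A\mid\Xi)\ge c\min(1,\Sigma).
\end{equation}
By monotone approximation, this extends to infinite sets disjoint from $B_n$.

When no edge is prescribed, $n$ is a constant. If $A$ meets $B_n$, then $\PP_\infty(0\lr A)\ge p_c^{dn}$ by the Harris inequality. Together with \eqref{low} and Lemma \ref{l:iicup}, this proves the first assertion of the theorem.

Let $E_\infty$ be the event that $\cC(0)\cap A$ is infinite. If $\sum_m\gamma_m<\infty$, then $\PP_\infty(E_\infty)=0$ by Lemma \ref{l:iicup} and the Borel--Cantelli lemma. If the series diverges, apply \eqref{low} to $A\setminus B_k$ and let $k\to\infty$. We obtain $\PP_\infty(E_\infty\mid\Xi)\ge c$ for every $\Xi$ of positive probability, with the same $c$. By Lévy's zero--one law, $\mathbf 1_{E_\infty}\ge c$ almost surely, that is, $\PP_\infty(E_\infty)=1$. \qed

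\medskip
\noindent{\em Proof of Corollary \ref{c:flat}.}
The set $A_m(x)$ is empty if $2^{m+1}\le\dist(x,A)$. Otherwise it is a $k$-dimensional cube or annulus, whose cardinality is comparable to $2^{mk}$. At each of its points, the $g_4$-potential of its counting measure is comparable to $\sum_{j=0}^m2^{j(k+4-d)}$. By the definition of the capacity and \eqref{dual},
\[
\Cp(A_m(x))\asymp2^{mk}\Big(\sum_{j=0}^m2^{j(k+4-d)}\Big)^{-1}.
\]
Thus $2^{-m(d-4)}\Cp(A_m(x))$ is comparable to $1$, to $(m+1)^{-1}$ or to $2^{m(k+4-d)}$ in the three cases. It remains to apply Theorems \ref{t:main} and \ref{t:wiener}. \qed

\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman, C. M. Newman, Tree graph inequalities and critical behavior in percolation models, J. Stat. Phys. 36 (1984) 107--143.

\bibitem{ASS1} A. Asselah, B. Schapira, P. Sousi, Local times and capacity for transient branching random walks, arXiv preprint (2023).

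\bibitem{ASS2} A. Asselah, B. Schapira, P. Sousi, Capacity in high dimensional percolation, arXiv preprint (2025).

\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson, P. Sosoe, Robust construction of the incipient infinite cluster in high dimensional critical percolation, arXiv preprint (2025).

\bibitem{DM} V. Dewan, S. Muirhead, Upper bounds on the one-arm exponent for dependent percolation models, Probab. Theory Related Fields 185 (2023) 41--88.

\bibitem{DL} J.-S. Dhersin, J.-F. Le Gall, Wiener's test for super-Brownian motion and the Brownian snake, Probab. Theory Related Fields 108 (1997) 103--129.

\bibitem{FH} R. Fitzner, R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, Electron. J. Probab. 22 (2017), no. 43.

\bibitem{Gr} G. Grimmett, Percolation, 2nd ed., Springer, 1999.

\bibitem{Ha} T. Hara, Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals, Ann. Probab. 36 (2008) 530--593.

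\bibitem{HHS} T. Hara, R. van der Hofstad, G. Slade, Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models, Ann. Probab. 31 (2003) 349--408.

\bibitem{HHH} M. Heydenreich, R. van der Hofstad, T. Hulshof, High-dimensional incipient infinite clusters revisited, J. Stat. Phys. 155 (2014) 966--1025.

\bibitem{HJ} R. van der Hofstad, A. A. Járai, The incipient infinite cluster for high-dimensional unoriented percolation, J. Stat. Phys. 114 (2004) 625--663.

\bibitem{HMS} T. Hutchcroft, E. Michta, G. Slade, High-dimensional near-critical percolation and the torus plateau, Ann. Probab. 51 (2023) 580--625.

\bibitem{KN} G. Kozma, A. Nachmias, Arm exponents in high dimensional percolation, J. Amer. Math. Soc. 24 (2011) 375--409.

\bibitem{La} D. A. Labutin, Wiener regularity for large solutions of nonlinear equations, Ark. Mat. 41 (2003) 307--339.

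\bibitem{Ly} R. Lyons, Random walks, capacity and percolation on trees, Ann. Probab. 20 (1992) 2043--2088.

\bibitem{MV} M. Marcus, L. Véron, Maximal solutions of equation $\Delta u=u^q$ in arbitrary domains, C. R. Math. Acad. Sci. Paris 344 (2007) 299--304.

\bibitem{OS} R. O'Donnell, R. A. Servedio, Learning monotone decision trees in polynomial time, SIAM J. Comput. 37 (2007) 827--844.

\bibitem{PS} R. Panis, B. Schapira, On reversing the Simon--Lieb inequality in high-dimensional percolation, preprint.

\bibitem{PP} R. Pemantle, Y. Peres, The critical Ising model on trees, concave recursions and nonlinear capacity, Ann. Probab. 38 (2010) 184--206.

\bibitem{Zh} Q. Zhu, On the critical branching random walk I, II, arXiv preprints (2016).

\end{thebibliography}

\end{document}
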